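\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\W}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Instance-Optimal Gaussian Deconvolution\\ of Discrete Signals in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a signal with $k$ atoms in $\R^d$ from photons blurred by a Gaussian kernel, or equivalently of the mixing measure of a spherical Gaussian mixture. We determine the local minimax complexity of \emph{every} signal, for all $k$ and $d$, up to a polynomial of universal degree, and we attain it in polynomial time. The atoms need not be separated, bounded or in general position. If any estimator, given the atom locations and unlimited computing power, reaches Wasserstein error $\varepsilon^{C}$ near a signal from $n$ photons, then our algorithm reaches error $\varepsilon$ without the locations in time polynomial in $n$, $d$ and $1/\varepsilon$. Here $C$ is an absolute constant and $\varepsilon$ is at most half the smallest weight. The complexity is read off from the $k\times k$ Gaussian Gram matrix of the atoms. We also construct confidence balls whose radii adapt to each atom separately, and in fixed dimension we describe the cost of full recovery through the pluricomplex Green function of the atoms.
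\end{abstract}

\section{Introduction}

Microscopes, telescopes and particle detectors return blurred and noisy pictures of point sources. When the blur is Gaussian, separating $k$ sources can require a number of photons exponential in $k$ (Moitra and Valiant, 2010). Yet many configurations are recovered without difficulty. Hundrieser, Manole, Litskevich and Munk (2025) proposed to explain this by a local minimax analysis. For $k$ equally bright sources and $t$ photons, they showed that the worst-case error is $t^{-1/2k}$, whereas an atom in an isolated cluster of $r$ sources can be located at the rate $t^{-1/2r}$. Their bounds are local in two senses: they depend on the signal, and they differ from atom to atom.

That analysis keeps $k$ and $d$ fixed, and it sees a signal only through the sizes of its clusters and the distances between them. This does not settle which signals are easy. Seventy sources on a short segment and seventy sources scattered over a small disc form clusters of the same size, but the first is far harder to resolve. A long chain of overlapping sources has no cluster structure at all. For large $k$, it is also unclear whether a statistically easy signal can be recovered by an efficient computation.

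We therefore ask, for an arbitrary signal, how many photons and how much computation its recovery requires. We answer both questions up to a polynomial. The answer is that deconvolution is no harder than the \emph{linear} problem of estimating the weights when the locations are known.

\subsection{Problem Setting}

Let $K$ be the standard Gaussian density on $\R^d$. Any known covariance reduces to this case. The signal is a probability measure
\[
\mu=\sum_{j=1}^k w_j\delta_{\theta_j},\qquad w:=\min_j w_j>0,
\]
with distinct but otherwise arbitrary atoms. Note that $k\le 1/w$. Uniform signals, with or without repeated atoms, are a special case. We observe independent draws $Y_1,\dots,Y_n$ from $K*\mu$. Remark~\ref{rem:bins} treats binned Poisson counts.

Since the atoms are unbounded, our loss is the Wasserstein distance for the cost $|x-y|\wedge1$:
\[
\W(\mu,\nu)=\|\mu-\nu\|_\W,\qquad
\|\xi\|_\W=\sup\Big\{\int\varphi\,d\xi:\ 0\le\varphi\le1,\ \mathrm{Lip}(\varphi)\le1\Big\}.
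\]
On a bounded domain it is equivalent to $W_1$. Our lower bounds hold over the small neighborhood
\[
\cN(\mu)=\Big\{\sum_j w_j'\delta_{\theta_j}:\ \sum_jw_j'=1,\ |w_j'-w_j|\le w/2\Big\},
\]
so they apply even to estimators that know $k$ and all the atoms. The geometry of the signal enters through the Gram matrix
\[
G=\big(e^{-|\theta_i-\theta_j|^2/4}\big)_{i,j\le k},\qquad \lambda=\lambda_{\min}(G).
\]

Running time counts arithmetic operations and draws of normal variables. The algorithms also solve symmetric eigenvalue problems and one linear program. These have polynomial size, and inverse-polynomial accuracy suffices for them.

\subsection{Theory: Main Results}

The following modulus measures how far mass can be transported among the atoms by a reweighting that $G$ barely detects:
\[
\omega_\mu(\tau)=\max\Big\{\Big\|\sum_jc_j\delta_{\theta_j}\Big\|_\W:\ \sum_jc_j=0,\ \|c\|_1\le1,\ c^\top Gc\le\tau\Big\}.
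\]
It is nondecreasing in $\tau$ and tends to zero as $\tau\to0$.

\begin{theorem}[Local minimax risk at every signal]\label{thm:main}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item For every $\mu$ and $n\ge1$,
\[
\mathcal R_n(\mu):=\inf_{\hat\mu}\sup_{\nu\in\cN(\mu)}\E_\nu\W(\hat\mu,\nu)\ \ge\ \frac w4\,\omega_\mu(n^{-2}).
\]
\item There is an algorithm with inputs $M$ and $\varepsilon$ that uses at most $M^C$ observations and operations and has the following guarantee. If
\[
\varepsilon\le w/2,\qquad M\ge\max(d,1/\varepsilon),\qquad \omega_\mu(1/M)\le\varepsilon^C,
\]
then with probability at least $1-1/M$ it returns a probability measure $\hat\mu$ with at most $k$ atoms such that $\W(\hat\mu,\mu)\le\varepsilon$.
\end{enumerate}
\end{theorem}

The algorithm is not given $k$. Since $\omega_\mu$ depends only on the atoms, the guarantee is uniform over $\cN(\mu)$ when $\varepsilon\le w/4$. Eliminating $\omega_\mu$ between the two parts gives our central conclusion.

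\begin{corollary}[Known locations and unlimited computation gain only a polynomial]\label{cor:gap}
Let $\varepsilon\le w/2$. If $\mathcal R_n(\mu)\le\varepsilon^{C+2}$, then the algorithm, run with $M=\max(d,1/\varepsilon,n^2)$, estimates $\mu$ to within $\varepsilon$ with probability at least $1-1/M$.
\end{corollary}

In this sense no signal exhibits a computational--statistical gap. The statement covers arbitrarily ill-conditioned signals, in which some groups of atoms can be recovered only as groups.

Our second theorem is local in the atom as well. For a function $f$ on the atoms, viewed as a vector in $\R^k$, consider the quotient in
\begin{equation}\label{eq:ri}
r_i(\tau)^2=\min_{f\ne0}\ \frac{\int(|x-\theta_i|^2\wedge1)f^2\,d\mu+\tau f^\top G^{-1}f}{\int f^2\,d\mu}.
\end{equation}
This is a $k\times k$ eigenvalue problem. The radius $r_i$ is small when a smooth function can single out a small neighborhood of $\theta_i$ from the rest of the signal.

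\begin{theorem}[Resolution of each atom]\label{thm:atom}
There is an absolute constant $C$ such that the following hold.
\begin{enumerate}
\item Let $B$ be a closed ball centered at $\theta_i$, of radius at most $r_i(n^{-2})/2$, that does not contain all the atoms. Then
\[
\inf_{\hat m}\sup_{\nu\in\cN(\mu)}\E_\nu|\hat m-\nu(B)|\ \ge\ \frac{w^{3/2}}{50}\,\big(r_i(n^{-2})\wedge1\big).
\]
\item Given only $M\ge\max(2,d,1/w)$, an algorithm using at most $M^C$ observations and operations returns a family of balls. With probability at least $1-1/M$ there are at most $Ck\log M$ of them, each contains an atom, and every $\theta_i$ with $r_i(1/M)\le1/2$ lies in one of radius at most $Cr_i(1/M)$.
\end{enumerate}
\end{theorem}

Thus an atom in an easy part of the signal is located accurately even when other parts cannot be resolved. If all atoms are wanted, the answer reduces to a single number.

\begin{corollary}[Full recovery]\label{cor:lambda}
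Let $k\ge2$ and $0<\varepsilon\le1/2$.
\begin{enumerate}
\item Some probability measure $\nu$ on a proper subset of the atoms satisfies $\TV(K*\mu,K*\nu)\le4k\sqrt\lambda$.
\item Given $w$ and $\lambda$, or lower bounds in their place, $(d/(w\lambda\varepsilon))^{O(1)}$ observations and operations suffice to find $k$ and to estimate every atom and weight to within $\varepsilon$, with probability at least $1-\varepsilon$.
\end{enumerate}
\end{corollary}

Finally, we describe $\lambda$ geometrically. Let $B_i(R)\subset\mathbb C^d$ be the open ball of radius $R$ about $\theta_i$. Define $g_i(R)=\inf_u\{-u(\theta_i)\}$, where $u\le0$ ranges over the plurisubharmonic functions on $B_i(R)$ such that $u(z)\le\log|z-\theta_j|+O(1)$ near every other atom $\theta_j\in B_i(R)$. Up to sign, this is the pluricomplex Green function with poles at the other atoms. Put
\[
\mathfrak g=\inf\{R^2:\ R^2\ge\log(2k),\ g_i(R)\le R^2\text{ for all }i\}.
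\]

\begin{theorem}[Geometry of the photon cost]\label{thm:green}
For every configuration in $\R^d$, we have $\mathfrak g\le\log(2k/\lambda)\le C_d\,\mathfrak g$, where $C_d$ depends only on $d$.
\end{theorem}

On the line, $g_i(R)=\sum_{j\ne i}\log_+(R/|\theta_j-\theta_i|)$. This is the logarithmic form of the product of distances in the local loss of Hundrieser et al.\ (2025). In higher dimensions, $g_i(R)$ is the supremum of $\sum\log(1/|\zeta|)$ over holomorphic maps from the unit disc into $B_i(R)$ sending $0$ to $\theta_i$, where $\zeta$ runs over the preimages of the other atoms (L\'arusson and Sigurdsson, 1998). We use this formula only for interpretation: a signal is hard to the extent that an analytic curve can thread many of its atoms.

\subsection{Estimators}

Both algorithms are methods of moments of degree $O(\log M)$. They refine a list of approximate atoms, halving its error in each round. A round restricts the signal to a window, estimates a compressed moment matrix there, and searches for polynomials $f$ such that $f^2\mu$ is concentrated near one point.

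Several ingredients are borrowed. The recursive compression of moment tensors is due to Liu and Li (2022), who also reduce the diameter of a mixture recursively. Diakonikolas and Kane (2024) extended the compression to logarithmic degree. Splitting one observation into two independent ones is known as data fission (Leiner et al., 2025). Minimizing the spread of a squared test function goes back to Backus and Gilbert (1968); see also Lasserre (2011). The new step is to show that these compressed moments reproduce, on the atoms, every function that matters in the problem with known locations.

\subsection{Connections to Gaussian Mixture Models and Further Implications}\label{sec:connections}

For fixed $k$, sharp minimax rates are due to Heinrich and Kahn (2018), Wu and Yang (2020) and Doss et al.\ (2023), and to Hundrieser et al.\ (2025) for uniform weights. Nguyen et al.\ (2026) track the dependence on separation. Gassiat and Naulet (2026) estimate $k$ by a spectral method whose analysis rests on the least eigenvalue of a Gaussian Gram matrix, and they determine the worst case over separated configurations. These results are optimal over classes of signals. Ours are coarser, but they match at each signal and are uniform in $k$ and $d$.

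On the algorithmic side, Tuan and Hiep (2026) estimate the density $K*\mu$ in polynomial time without separation. Their output is a sampler, not an estimate of $\mu$. The polynomial-time methods for $\mu$ known to us require separation or algebraic nondegeneracy when $k$ grows. The first two examples below show that Corollary~\ref{cor:lambda} covers both conditions. All three are verified in Appendix~A.

\emph{Separated atoms.} If $|\theta_i-\theta_j|^2\ge c\log(2k)$ for $i\ne j$, then $\lambda\ge(2k)^{-C(c)}$. This is the separation threshold of Regev and Vijayaraghavan (2017). Liu and Li (2022) need separation $(\log k)^{1/2+c}$, and Diakonikolas and Kane (2024) assume that all pairwise distances are comparable.

\emph{Nondegenerate atoms.} Suppose $|\theta_j|\le L$ with $L\ge2$, and the matrix with columns $\theta_j^{\otimes l}$ has $k$-th singular value $s$. Then $\lambda\ge e^{-2}s^2/(k\,l!\,L^{2l})$. Such conditions underlie the tensor methods of Hsu and Kakade (2013), Anderson et al.\ (2014) and Bhaskara et al.\ (2014).

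\emph{A cluster below the diffraction limit.} Let $\theta_j=\delta z_j$ with a fixed shape $z_1,\dots,z_k$. Let $m$ be the least degree at which polynomials interpolate arbitrary values on the shape. Then $\lambda\asymp\delta^{2m}$ as $\delta\to0$ (cf.\ Barthelm\'e and Usevich, 2021), so full recovery costs $\delta^{-\Theta(m)}$ photons. For collinear points $m=k-1$, while for generic planar points $m\sim\sqrt{2k}$. With seventy sources the two degrees are $69$ and $11$.

\begin{remark}[Binned Poisson data]\label{rem:bins}
In the imaging model, one observes independent counts $\mathrm{Poi}(t\,K*\mu(B_l))$ over bins $B_l$ that partition a window $\Omega$. The counts are a function of $\mathrm{Poi}(t)$ many draws from $K*\mu$, so our lower bounds hold with $t$ in place of $n$. Conversely, scatter each photon uniformly in its bin. Suppose the bins have diameter at most $t^{-2}d^{-1/2}$, and $\Omega$ contains the balls of radius $\sqrt d+2\sqrt{\log t}$ about the atoms. The resulting intensity is then within $O(1/t)$ of $tK*\mu$ in $L^1$. Outside an event of probability $O(1/t)$ this yields $t/2$ exact draws, so the upper bounds carry over too.
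\end{remark}

\subsection{Outline}

Section~\ref{sec:gram} compares Gram matrices, Section~\ref{sec:mom} constructs the estimators, and Section~\ref{sec:lower} constructs the least favorable alternatives. Section~\ref{sec:outlook} discusses limitations. Proofs are in the appendices.

\subsection{Notation}

We write $|\cdot|$ for Euclidean and Frobenius norms, and $\preceq$ for the positive semidefinite order. Let $G_\beta=(e^{-\beta|\theta_i-\theta_j|^2})$, so that $G=G_{1/4}$, and let $|c|_G^2=c^\top Gc$. For a function $f$ on the atoms, $\|f\|_\beta^2=f^\top G_\beta^{-1}f$. This is the least squared norm of an interpolant in the reproducing kernel Hilbert space of $e^{-\beta|x-y|^2}$. We use the standard facts
\begin{equation}\label{eq:rkhs}
\|f\|_\infty\le\|f\|_\beta,\qquad \|e^{-\beta|\cdot-y|^2}\|_\beta\le1,\qquad \|fg\|_{\alpha+\beta}\le\|f\|_\alpha\|g\|_\beta,
\end{equation}
where $\|\cdot\|_\infty$ is the maximum over the atoms. Constants are absolute unless indicated otherwise.

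\section{Comparison Inequalities for Gram Matrices}\label{sec:gram}

Moments naturally produce the kernel $e^{\ip xy}$. It differs from a Gaussian kernel by radial factors whose direct estimation costs $e^{\Omega(d)}$. On $k$ points, these factors cost only $k$. This follows from a form of the Schur product inequality of Vyb\'iral (2020).

\begin{lemma}[Radial factors]\label{lem:trace}
For $0\le\alpha\le\beta$ and $a\in\R^d$,
\[
G_\alpha\preceq kG_\beta\qquad\text{and}\qquad G_\beta\preceq k\big(e^{4\beta\ip{\theta_i-a}{\theta_j-a}}\big)_{i,j}.
\]
In particular, $(\sum_jc_j)^2\le k\,c^\top G_\beta c$, and $\|1\|_\beta\le\sqrt k$ for $\beta>0$.
\end{lemma}

Our estimator can access only a wide Gaussian kernel, while the lower bounds involve a narrower one. Changing the width costs only a polynomial.

\begin{lemma}[Change of bandwidth]\label{lem:band}
For $0<\alpha<\beta$ there is $s\in(0,1)$, depending only on $\beta/\alpha$, such that the following hold.
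\begin{enumerate}
\item $\lambda_{\min}(G_\alpha)\ge k^{-1}(\lambda_{\min}(G_\beta)/k)^{1/s}$.
\item If $\|f\|_\beta\le T$ and $\gamma>0$, then some $g$ satisfies $\|f-g\|_\infty\le\gamma$ and $\|g\|_\alpha\le\sqrt k\,T(T/\gamma)^{1/s}$.
\end{enumerate}
\end{lemma}

The last lemma converts a small modulus into an approximation property.

\begin{lemma}[Duality]\label{lem:dual}
Let $0<\tau\le1$, and let $\varphi:\R^d\to[0,1]$ be $1$-Lipschitz. Then some $f$ satisfies $\|f-\varphi\|_\infty\le\omega_\mu(\tau)$ and $\|f\|_{1/4}\le4\sqrt{k/\tau}$.
\end{lemma}

\section{The Localized Method of Moments Estimator}\label{sec:mom}

We fix large absolute constants $p$, $C_0$ and $M_0$, in this order. Let $M\ge\max(M_0,d,1/w)$ be an integer, and set
\[
J=\lceil C_0\log M\rceil\le M.
\]
Thus $k\le M$ and $e^J=M^{O(1)}$. Every estimation step uses fresh observations.

\subsection{Windowed Moments}

Let $R\ge\sqrt J$. Suppose we have a set $\cA$ of at most $M$ points, called \emph{anchors}, such that every atom is within $R$ of $\cA$. For $a\in\cA$ and $Z\sim N(0,I)$, define
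\begin{gather*}
S_a=\{y:\ip{y-a}{b-a}\le4R|b-a|\text{ for all }b\in\cA\},\\
\chi_a(x)=\mathbb P(x+\sqrt2Z\in S_a),\qquad \mu_a=\chi_a\mu.
\end{gather*}
The window $\chi_a$ keeps nearby atoms and suppresses distant ones.

\begin{lemma}\label{lem:window}
If $|x-a|\le2R$, then $\chi_a(x)\ge1-Me^{-J}$. If $\theta$ is an atom, $D=|\theta-a|$ and $0\le u\le1/100$, then
\[
\chi_a(\theta)\,(1+D^2/R^2)\,e^{uJD^2/R^2}\le145\,e^{144uJ}.
\]
\end{lemma}

Write $\psi(x)=(1,(x-a)/(20R))\in\R^{d+1}$ and $\beta_R=J/(5000R^2)$.

\begin{proposition}[Compressed moments]\label{prop:mom}
For each anchor $a$, using $M^{O(1)}$ observations and operations, one can construct a polynomial map $\Phi:\R^d\to\R^N$ with $N\le M$, together with estimates of
\[
\int\Phi\,d\mu_a\qquad\text{and}\qquad\int(\Phi\otimes\psi)(\Phi\otimes\psi)^\top d\mu_a.
\]
Write $f_h=\ip h\Phi$. With probability at least $1-M^{-p}$, the following hold.
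\begin{enumerate}
\item Every estimated entry has error at most $M^{-10p}$.
\item For every $g$ with $\|g\|_{\beta_R}\le M^p$, there is $h\in\R^N$ with $|h|\le M^{p+1}$ and
\[
\int(g-f_h)^2\,(1+|x-a|^2/R^2)\,d\mu_a\le M^{-p}.
\]
\end{enumerate}
\end{proposition}

These estimates determine a plug-in estimate of $\int qf_h^2\,d\mu_a$ for every polynomial $q$ of degree at most two. Below, a hat denotes such an estimate.

\subsection{Estimating the Locations}

Let $\rho$ range over the numbers $2^l\sqrt J$, $l\in\mathbb Z$, that lie in $[M^{-1/2},2M)$. We compute lists $\cC_\rho\subset\R^d$ in decreasing order of $\rho$. To \emph{prune} a finite set means to keep a maximal subset whose points are more than $\rho/2$ apart. The first list is obtained by pruning $M^2$ raw observations. Each later list is computed as follows.

\begin{itemize}
\item[1.] Put $R=\max(2\rho,\sqrt J)$, and apply Proposition~\ref{prop:mom} with the anchors $\cA=\cC_R$.
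\item[2.] Draw a $d'\times d$ matrix $P$ with independent $N(0,1/d')$ entries, where $d'=\lceil C_0\log M\rceil$.
\item[3.] Consider all $a'\in\cC_{2\rho}$, all $a\in\cA$ with $|a-a'|\le2R$, and all $b\in\frac{\rho}{100\sqrt{d'}}\mathbb Z^{d'}$ with $|b-Pa'|\le5\rho$. For each triple, estimate the quadratic forms
\[
\mathsf m(h)=\int f_h^2\,d\mu_a,\qquad \mathsf q(h)=\rho^{-2}\int|Px-b|^2f_h^2\,d\mu_a+M^{-3p}|h|^2.
\]
If some $h\ne0$ satisfies $\hat{\mathsf q}(h)\le\hat{\mathsf m}(h)/2500$, choose one and \emph{report} the plug-in estimate of $a+\int(x-a)f_h^2\,d\mu_a/\mathsf m(h)$.
\item[4.] Prune the reports to obtain $\cC_\rho$.
\end{itemize}

We stop if a list has more than $M$ points. The test in Step 3 is an eigenvalue problem. By comparing volumes, there are $e^{O(d')}=M^{O(1)}$ choices of $b$, and they can be enumerated coordinate by coordinate. The total cost is therefore $M^{O(1)}$.

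Call $\theta_i$ \emph{eligible at $\rho$} if $\rho\ge\sqrt J$, or if $r_i(1/M)\le\min(1/2,\rho/2000)$.

\begin{proposition}\label{prop:loc}
With probability at least $1-1/(2M)$, the following hold for every $\rho$. The list $\cC_\rho$ has at most $k$ points, each within $\rho/4$ of an atom. Every atom eligible at $\rho$ is within $\rho$ of $\cC_\rho$.
\end{proposition}

\subsection{Estimating the Weights}

Let $\varepsilon\le w/2$ and $\sigma=c_0\varepsilon^5$, where $c_0$ is a small absolute constant. Define the kernel
\[
\kappa_y(x)=(1+|x-y|^2/\sigma^2)^{-1}.
\]
Its reciprocal is quadratic, which lets us estimate $\int\kappa_y\,d\mu$ from the same moments. Let $\cC=\cC_\rho$ for the radius $\rho\in[\sigma^3/2,\sigma^3)$. Apply Proposition~\ref{prop:mom} with $R=\sqrt J$ and $\cA=\cC_R$. For $y\in\cC$, take the nearest anchor $a$ and put
\[
\Lambda_y(h)=2\int f_h\,d\mu_a-\int\frac{f_h^2}{\kappa_y}\,d\mu_a-M^{-3p}|h|^2,\qquad \hat u(y)=\max_h\hat\Lambda_y(h).
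\]
Our estimator $\hat\mu$ is a probability measure on $\cC$ that minimizes $\max_{y\in\cC}|\int\kappa_y\,d\hat\mu-\hat u(y)|$. This is a linear program.

\begin{proposition}\label{prop:weights}
Suppose $M_*\ge1$, $\omega_\mu(1/M_*)\le\sigma^7$ and $M\ge M_*\sigma^{-14}$. Then with probability at least $1-1/M$, the measure $\hat\mu$ has at most $k$ atoms and $\W(\hat\mu,\mu)\le\varepsilon$.
\end{proposition}

\section{Minimax Lower Bounds}\label{sec:lower}

The lower bounds use two hypotheses with the same atoms. Their statistical distance is controlled by $G$, in any dimension.

\begin{lemma}\label{lem:tv}
For all $c\in\R^k$, we have $\|\sum_jc_jK(\cdot-\theta_j)\|_{L^1}\le\sqrt k\,|c|_G$.
\end{lemma}

\begin{proposition}\label{prop:lower}
Let $0<\tau\le1$.
\begin{enumerate}
\item Some $\nu\in\cN(\mu)$ has $\W(\mu,\nu)=w\,\omega_\mu(\tau)$ and $\TV(K*\mu,K*\nu)\le\sqrt\tau/2$.
\item Let $B$ be a closed ball centered at $\theta_i$, of radius at most $r_i(\tau)/2$, that misses some atom. Then some $\nu\in\cN(\mu)$ has
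\[
\nu(B)-\mu(B)\ge w^{3/2}(r_i(\tau)\wedge1)/16,\qquad \TV(K*\mu,K*\nu)\le\sqrt\tau/4.
\]
\item If $k\ge2$, some probability measure $\nu$ on a proper subset of the atoms has $\TV(K*\mu,K*\nu)\le4k\sqrt\lambda$.
\end{enumerate}
\end{proposition}

\section{Outlook and Discussion}\label{sec:outlook}

The Gram matrix of the atoms governs both the statistical and the computational cost of Gaussian deconvolution, at every signal. Three limitations remain.

\paragraph{Exponents.} Our bounds match up to polynomials in the sample size and in the accuracy. The exponent $C$ is large, and the algorithm is not intended for practical use. We do not recover the exact exponents known for fixed $k$.

\paragraph{Weights.} The upper bounds apply to uniform signals, but the lower bounds perturb the weights. We do not claim them when the weights are known to be exactly equal. Our costs are also polynomial in $1/w$, and we leave open what happens when some atoms are superpolynomially faint.

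\paragraph{Kernels.} Both the splitting of observations and Lemma~\ref{lem:band} use that $K$ is Gaussian. We do not know whether Corollary~\ref{cor:gap} has an analogue for band-limited kernels such as the Airy disk.

\appendix
\section{Proofs for Section 1}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:atom}}

If two parameters are at distance $\Delta$ and the corresponding data laws are at total variation distance $v$, then the minimax risk is at least $\Delta(1-v)/2$. Total variation grows at most linearly in the sample size. Both lower bounds therefore follow from Proposition~\ref{prop:lower}(i)--(ii) with $\tau=n^{-2}$.

For Theorem~\ref{thm:main}(ii), call the input budget $M_*$. Since $\varepsilon\le1/2$, we have $\varepsilon^C\le\sigma^7$ for large $C$. Apply Proposition~\ref{prop:weights} with $M=\lceil\max(M_0,M_*\sigma^{-14})\rceil=M_*^{O(1)}$.

For Theorem~\ref{thm:atom}(ii), monotonicity of $r_i$ lets us assume that $M\ge M_0$ is an integer. Return the closed balls of radius $\rho$ about the points of $\cC_\rho$, for all $O(\log M)$ radii. By \eqref{eq:rkhs}, $\int f^2d\mu\le\|f\|_{1/4}^2$, so
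\begin{equation}\label{eq:rlow}
r_i(1/M)\ge M^{-1/2}.
\end{equation}
Hence, if $r_i=r_i(1/M)\le1/2$, one of the radii lies in $[2000r_i,4000r_i)$. Proposition~\ref{prop:loc} gives the claim. \qed

\subsection{Proofs of Corollaries~\ref{cor:gap} and~\ref{cor:lambda}}

Under the hypothesis of Corollary~\ref{cor:gap}, Theorem~\ref{thm:main}(i) gives $\omega_\mu(n^{-2})\le4\varepsilon^{C+2}/w\le\varepsilon^C$. So Theorem~\ref{thm:main}(ii) applies.

Corollary~\ref{cor:lambda}(i) is Proposition~\ref{prop:lower}(iii). For (ii), the inequality $\|c\|_1\le\sqrt{k/\lambda}\,|c|_G$ gives $\omega_\mu(\tau)\le\sqrt{\tau/(w\lambda)}$. At the stated cost, Theorem~\ref{thm:main} therefore yields $\hat\mu$ with at most $k$ atoms and $\W(\hat\mu,\mu)\le w\varepsilon\sqrt\lambda/4$.

The true atoms are $2\sqrt\lambda$-separated, because $\lambda\le1-G_{ij}\le|\theta_i-\theta_j|^2/4$. Each has an atom of $\hat\mu$ within $\varepsilon\sqrt\lambda/2$, as otherwise $\W(\hat\mu,\mu)\ge w\varepsilon\sqrt\lambda/2$. This matches the two sets of atoms bijectively. Testing against $(\sqrt\lambda-|x-\theta_j|)_+$ gives $|\hat w_j-w_j|\le\varepsilon$. \qed

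\subsection{Proof of Theorem~\ref{thm:green}}

\emph{Step 1. The first inequality.} The minimal interpolant $f$ of the indicator of $\theta_i$ has squared norm $(G^{-1})_{ii}\le1/\lambda$. It is entire, and the reproducing property gives $|f(z)|\le\lambda^{-1/2}e^{|\operatorname{Im}z|^2/2}$. So $\log|f|-\frac12\log(1/\lambda)-R^2/2$ is admissible in the definition of $g_i(R)$. For $R^2=\log(2k/\lambda)$, this shows $g_i(R)\le R^2$.

\emph{Step 2. Local interpolants.} From now on, constants may depend on $d$. Let $R^2\ge\log(2k)$ satisfy $g_i(R)\le R^2$ for all $i$. Fix $i$, translate so that $\theta_i=0$, and choose an admissible $u$ with $-u(0)\le R^2+1$. We follow the classical method of singular weights. The theorem of Ohsawa and Takegoshi (1987) states that, for a plurisubharmonic $v$ on $B_i(R)$ with $v(0)>-\infty$, there is a holomorphic $F$ with
\[
F(0)=1,\qquad R^{-2d}\int_{B_i(R)}|F|^2e^{-v}\le Ce^{-v(0)}.
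\]
Take $v=2du$. Then $e^{-v}$ is not integrable near any other atom in the ball, so $F$ vanishes at these atoms. Since $v\le0$, the mean value inequality gives $|F|\le Ce^{dR^2}$ on $|z|\le R/2$. Averaging $F(z)$ with $\overline{F(\bar z)}$, we may assume that $F$ is real on $\R^d$.

\emph{Step 3. Global interpolants.} By Cauchy's estimate, the homogeneous part of $F$ of degree $l$ is at most $Ce^{dR^2}(2|z|/R)^l$. Let $Q$ be the Taylor polynomial of degree $N=\lceil AR^2\rceil\le2AR^2$, with $A$ large. Then $|Q-F|\le Ce^{dR^2}2^{-N}\le1/(2k)$ on $|z|\le R/4$, and everywhere
\[
|Q(z)|\le2Ce^{dR^2}\max(1,4|z|/R)^N\le2Ce^{dR^2+32A|z|^2}.
\]
Let $f_i(x)=Q(x)e^{-\beta|x|^2}$, with $\beta\ge64A$ a large constant. Then $|f_i(x)|\le1/(2k)$ for real $x$ with $|x|\ge R/4$. The integral formula for the norm associated with the kernel $e^{2\beta\ip xy}$ gives
\[
\|f_i\|_\beta^2\le(2\beta/\pi)^d\int_{\mathbb C^d}|Q|^2e^{-2\beta|z|^2}\le e^{C'R^2}.
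\]
The matrix $\mathbf F=(f_i(\theta_j))$ is entrywise within $1/(2k)$ of the identity. Therefore
\[
|c|^2/4\le|\mathbf Fc|^2\le ke^{C'R^2}c^\top G_\beta c.
\]
Lemma~\ref{lem:band}(i) now yields $\log(2k/\lambda)\le C_dR^2$. \qed

\subsection{The examples of Section~\ref{sec:connections}}

For separated atoms, take $\beta=\max(1,1/c)$. The off-diagonal entries of $G_\beta$ are at most $1/(2k)$, so $\lambda_{\min}(G_\beta)\ge1/2$ and Lemma~\ref{lem:band}(i) applies. The other examples follow from the expansion
\[
c^\top G_\alpha c=\sum_{l\ge0}\frac{(2\alpha)^l}{l!}\Big|\sum_jc_je^{-\alpha|\theta_j|^2}\theta_j^{\otimes l}\Big|^2.
\]
For nondegenerate atoms, keep one term with $\alpha=L^{-2}$ and use $G_\alpha\preceq kG$. For the cluster, take $\alpha=1/4$. The terms with $l\le m$ give $\lambda\gtrsim\delta^{2m}$, and a vector $c$ that annihilates all terms with $l<m$ gives $\lambda\lesssim\delta^{2m}$. These constants depend on the shape. \qed

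\section{Proofs for Section~\ref{sec:gram}}

\subsection{Proof of Lemma~\ref{lem:trace}}

Let $u_j,v_j$ be vectors in a real Hilbert space. The operator $\sum_jc_j\,u_j\otimes v_j$ has rank at most $k$. Its squared trace is therefore at most $k$ times its squared Hilbert--Schmidt norm:
\[
\Big(\sum_jc_j\ip{u_j}{v_j}\Big)^2\le k\sum_{i,j}c_ic_j\ip{u_i}{u_j}\ip{v_i}{v_j}.
\]
First take $u_j=v_j$ with Gram matrix $G_{(\beta-\alpha)/2}$. This gives $\mathbf 1\mathbf 1^\top\preceq kG_{\beta-\alpha}$. Entrywise multiplication by $G_\alpha$ preserves the order and proves the first inequality.

For the second, let $a=0$ and choose a feature map with $\ip{e(x)}{e(y)}=e^{\beta\ip xy}$. Taking $u_j=e(\theta_j)$ and $v_j=e(-\theta_j)$ gives
\[
\big(e^{-\beta|\theta_i|^2-\beta|\theta_j|^2}\big)\preceq k\big(e^{2\beta\ip{\theta_i}{\theta_j}}\big).
\]
Multiply entrywise by $(e^{2\beta\ip{\theta_i}{\theta_j}})$. \qed

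\subsection{Proof of Lemma~\ref{lem:band}}

Let $\|c\|_1=1$ and $F(z)=\sum_{i,j}c_ic_je^{-z|\theta_i-\theta_j|^2}$. This entire function satisfies $|F|\le1$ on the right half-plane. By Lemma~\ref{lem:trace}, $0\le F\le kF(\alpha)$ on $[0,\alpha]$. Let $s$ be the harmonic measure, seen from $\beta$, of the slit in the domain $\{\operatorname{Re}z>0\}\setminus(0,\alpha]$. It depends only on $\beta/\alpha$. The two-constants theorem gives
\[
F(\beta)\le(kF(\alpha))^s.
\]
Since $1/k\le|c|^2\le1$, this proves (i).

For (ii), we have $|\ip cf|\le T\min\{1,(kF(\alpha))^{s/2}\}$. If $|\ip cf|>\gamma$, then $\sqrt{kF(\alpha)}\ge(\gamma/T)^{1/s}$. In that case $|\ip cf|\le T\le T'\sqrt{F(\alpha)}$, where $T'=\sqrt k\,T(T/\gamma)^{1/s}$. By homogeneity,
\[
\ip cf\le\gamma\|c\|_1+T'(c^\top G_\alpha c)^{1/2}\qquad\text{for all }c.
\]
The right side is the support function of the compact convex set $\{e+g:\|e\|_\infty\le\gamma,\ \|g\|_\alpha\le T'\}$. Hence $f$ belongs to this set. \qed

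\subsection{Proof of Lemma~\ref{lem:dual}}

Write $\omega=\omega_\mu(\tau)\le1$. By homogeneity, $\ip c\varphi\le\omega\|c\|_1+\omega\tau^{-1/2}|c|_G$ whenever $\sum_jc_j=0$. Comparing support functions as above, we obtain $\varphi=e+f_0+b$ on the atoms, where $\|e\|_\infty\le\omega$, $\|f_0\|_{1/4}\le\tau^{-1/2}$ and $b$ is constant. Evaluating at one atom gives $|b|\le3\tau^{-1/2}$. Take $f=f_0+b$ and use $\|1\|_{1/4}\le\sqrt k$. \qed

\section{Proofs for Section~\ref{sec:mom}}

\subsection{Proof of Lemma~\ref{lem:window}}

If $|x-a|\le2R$, each constraint defining $S_a$ holds at $x$ with margin $2R$. It therefore fails at $x+\sqrt2Z$ with probability at most $e^{-R^2}\le e^{-J}$. A union bound proves the first claim.

The second claim is immediate for $D\le12R$. For $D>12R$, choose $b\in\cA$ within $R$ of $\theta$, and let $v=(b-a)/|b-a|$. Then $\ip{\theta-a}v\ge D-2R\ge4R+D/2$, so $\chi_a(\theta)\le e^{-D^2/16}$. Since $1\le J\le R^2$, the left side of the claim is at most $(1+D^2)e^{-D^2/16+D^2/100}\le1$. \qed

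\subsection{Proof of Proposition~\ref{prop:mom}}

Write $\eta=1/(20R)$ and $D=|x-a|$.

\emph{Step 1. Unbiased estimators.} Let $Y=X+Z$ be an observation, with $X\sim\mu$. Draw $Z'\sim N(0,I)$ and $Z''\sim N(0,2I)$, and put
\[
Y'=Y+Z',\qquad V=Y-Z'+\mathrm iZ''.
\]
Given $X=x$, these vectors are independent and $\mathbb P(Y'\in S_a)=\chi_a(x)$. Moreover, $\zeta=V-x$ has independent circular complex Gaussian coordinates with $\E|\zeta_1|^2=4$.

Let $T$ be a tensor of order $l\le2J+2$ over $\R^{d+1}$ with $|T|\le1$. Symmetrizing $T$ does not increase its norm, so
\[
\ip T{\psi(V)^{\otimes l}}=\sum_{j=0}^l\binom lj\eta^j\ip{T_j}{\zeta^{\otimes j}},
\]
where the $T_j$ are symmetric, $T_0=\ip T{\psi(x)^{\otimes l}}$ and $|T_j|\le|\psi(x)|^{l-j}$. The summands are orthogonal, and $\E|\ip{T_j}{\zeta^{\otimes j}}|^2=4^jj!\,|T_j|^2$. Hence the statistic $\mathbf 1\{Y'\in S_a\}\ip T{\psi(V)^{\otimes l}}$ has mean $\int\ip T{\psi^{\otimes l}}d\mu_a$. Since $\binom ljj!\le l^j$, its second moment is at most
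\begin{equation}\label{eq:var}
\int(|\psi|^2+4\eta^2l)^l\,d\mu_a\le e^J\int e^{JD^2/(100R^2)}d\mu_a\le e^{3J}.
\end{equation}
Here we used $l\le4J$, $J\le R^2$ and Lemma~\ref{lem:window}. By Chebyshev's inequality, averaging the real parts of $M^{O(1)}$ copies achieves any prescribed inverse-polynomial error and failure probability.

\emph{Step 2. Compression.} Put $\Phi_0=1$. For $l=1,\dots,J$, let
\[
\Xi_l=\Phi_{l-1}\otimes\psi,\qquad\Sigma_l=\int\Xi_l\Xi_l^\top d\mu_a.
\]
Compute a symmetric estimate $\hat\Sigma_l$ with operator norm error at most $\xi$, where $\xi=M^{-O(1)}$ is chosen below. Let the rows of $U_l$ be orthonormal eigenvectors for its $M$ largest eigenvalues, or all its eigenvectors if there are fewer than $M$. Set $\Phi_l=U_l\Xi_l$, and finally $\Phi=\Phi_J$.

Inductively, $\Phi_l=Q_l\psi^{\otimes l}$ for a matrix $Q_l$ with orthonormal rows. So every entry to be estimated, including those in the statement, has the form treated in Step 1. The recursion evaluates $\Phi_l(V)$ in polynomial time without forming $Q_l$. This proves the cost bound and (i).

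Let $e_l^2=|\Xi_l|^2-|\Phi_l|^2$. Since $\Sigma_l$ has rank at most $k\le M$, every discarded eigenvalue of $\hat\Sigma_l$ is at most $\xi$. The compression of $\Sigma_l$ to the discarded subspace thus has norm at most $2\xi$ and rank at most $M$. It follows that $\int e_l^2\,d\mu_a\le2M\xi$. With $\Psi=\psi^{\otimes J}$ and $Q=Q_J$, telescoping gives
\[
|\Psi-Q^\top Q\Psi|^2=|\Psi|^2-|\Phi|^2=\sum_{l=1}^Je_l^2\,|\psi|^{2(J-l)}.
\]
We have $e_l\le|\psi|^l$ and $1+D^2/R^2\le400|\psi|^2$. By Cauchy--Schwarz and \eqref{eq:var},
\begin{equation}\label{eq:loss}
\int|\Psi-Q^\top Q\Psi|^2(1+D^2/R^2)\,d\mu_a\le400J(2M\xi)^{1/2}\Big(\int|\psi|^{4J+4}d\mu_a\Big)^{1/2}\le M^{-4p}
\end{equation}
for a suitable $\xi=M^{-O(1)}$.

\emph{Step 3. Approximation.} Write $\beta=\beta_R$, and note that $4e\beta\le J\eta^2$. By the second inequality of Lemma~\ref{lem:trace}, $g$ agrees on the atoms with a power series
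\[
\sum_{j\ge0}\ip{g_j}{(x-a)^{\otimes j}},\qquad\text{where}\quad\sum_{j\ge0}\frac{j!\,|g_j|^2}{(4\beta)^j}\le k\|g\|_\beta^2\le M^{2p+1}.
\]
By Cauchy--Schwarz, the square of its tail beyond degree $J$ is at most
\[
M^{2p+1}\sum_{j>J}\frac{(4\beta D^2)^j}{j!}\le M^{2p+1}e^{-J+4e\beta D^2}\le M^{2p+1}e^{-J+JD^2/(400R^2)}.
\]
By Lemma~\ref{lem:window}, the integral of this against $(1+D^2/R^2)\mu_a$ is at most $145M^{2p+1}e^{-J/2}$. For large $C_0$, this is at most $M^{-p}/4$.

The terms of degree at most $J$ can be written as $\ip H\Psi$, where
\[
|H|^2=\sum_{j\le J}\frac{|g_j|^2}{\binom Jj\eta^{2j}}\le M^{2p+1}.
\]
The inequality holds because $\binom Jj\eta^{2j}\ge(J\eta^2/j)^j\ge(4\beta)^j/j!$. Put $h=QH$. Then $|h|\le M^{p+1}$ and $\ip H\Psi-f_h=\ip H{\Psi-Q^\top Q\Psi}$. Combining \eqref{eq:loss} with the tail bound proves (ii). \qed

\subsection{Proof of Proposition~\ref{prop:loc}}

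It suffices to prove two statements in each round: every report is within $\rho/4$ of an atom, and every eligible atom is within $\rho/4$ of a report. Indeed, no atom is within $\rho/4$ of two points of the pruned list, and every report is within $\rho/2$ of that list.

In the first round $\rho\ge M$. Except with probability $e^{-\Omega(M)}$, every atom is sampled and all noise vectors have length at most $M/4$. So both statements hold, with the observations as reports.

Now assume the conclusion for all larger radii. Then $\cC_R$ is a valid set of anchors, and an atom eligible at $\rho$ is within $2\rho$ of $\cC_{2\rho}$. We work on the event that Proposition~\ref{prop:mom} succeeds at every anchor and that
\begin{equation}\label{eq:jl}
|v|/2\le|Pv|\le2|v|
\end{equation}
for all coordinate vectors and all differences of points in $\operatorname{supp}\mu\cup\cC_{2\rho}$. By the chi-square bound underlying the Johnson--Lindenstrauss lemma, \eqref{eq:jl} fails with probability at most $M^{-p}$. Over all rounds, the total failure probability is at most $1/(2M)$.

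\emph{Step 1. Estimation errors.} We have $R/\rho\le M$, $|P|\le2\sqrt d$ and $|Pa-b|\le7\sqrt dR$. By Proposition~\ref{prop:mom}(i), the plug-in errors in $\mathsf m(h)$, $\mathsf q(h)$ and $\rho^{-1}\int(x-a)f_h^2\,d\mu_a$ are therefore at most $M^{-8p}|h|^2$.

\emph{Step 2. Every report is accurate.} Suppose $h$ passes the test. Since $\hat{\mathsf q}(h)\ge M^{-3p}|h|^2/2$, we may normalize $\hat{\mathsf m}(h)=1$, and then $|h|^2\le M^{3p}$. The errors of Step 1 are thus at most $M^{-5p}$. Consequently, $\pi=f_h^2\mu_a/\mathsf m(h)$ is a probability measure on the atoms with
\[
\int|Px-b|^2\,d\pi\le(\rho/40)^2.
\]
Let $\bar x$ be its mean. By \eqref{eq:jl}, $|\bar x-a'|\le11\rho$, so $|\bar x-a|\le8R$. Step 1 then shows that the report is within $\rho/100$ of $\bar x$. Again by \eqref{eq:jl},
\[
\int|x-\bar x|^2d\pi=\frac12\iint|x-x'|^2\,d\pi\,d\pi\le4\int|Px-b|^2d\pi\le(\rho/20)^2.
\]
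So some atom is within $\rho/20$ of $\bar x$, and hence within $\rho/4$ of the report. If in addition $|b-P\theta_i|\le\rho/200$, then $|\bar x-\theta_i|\le2(\rho/40+\rho/200)$, and the report is within $\rho/4$ of $\theta_i$ itself.

\emph{Step 3. A test function for each eligible atom.} Let $\theta_i$ be eligible. Choose $a'\in\cC_{2\rho}$ within $2\rho$ of it, and $a\in\cC_R$ within $R$ of it. Choose a lattice point $b$ within $\rho/200$ of $P\theta_i$. The algorithm examines this triple. We construct $g$ such that
\begin{equation}\label{eq:g}
\|g\|_{\beta_R}\le M^p,\qquad\int g^2d\mu_a\ge\frac12,\qquad\int|x-\theta_i|^2g^2d\mu_a\le\Big(\frac\rho{1000}\Big)^2\int g^2d\mu_a.
\end{equation}

Suppose first that $\rho\ge\sqrt J$, so that $R=2\rho$. Take $g=w_i^{-1/2}e^{-\beta_R|x-\theta_i|^2}$. The first two conditions follow from \eqref{eq:rkhs} and Lemma~\ref{lem:window}. Let $\ell=\rho/2000$. Then $2\beta_R\ell^2$ is a fixed positive multiple of $J$, so it exceeds $\log(2M)$ for large $C_0$. The atoms farther than $\ell$ from $\theta_i$ contribute at most $M\ell^2e^{-2\beta_R\ell^2}\le\ell^2/2$ to $\int|x-\theta_i|^2g^2d\mu_a$. The others contribute at most $\ell^2\int g^2d\mu_a$. This proves \eqref{eq:g}.

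Suppose instead that $\rho<\sqrt J$. Then $R=\sqrt J$, $\beta_R=1/5000$ and $r:=r_i(1/M)\le\min(1/2,\rho/2000)$. Let $f$ attain the minimum in \eqref{eq:ri}, with $\int f^2d\mu=1$, and put $\tilde f=fe^{-|x-\theta_i|^2/4}$. By \eqref{eq:rkhs}, $\|\tilde f\|_{1/2}\le\sqrt M$. For $u\ge0$,
\[
u^2e^{-u^2/2}\le u^2\wedge1,\qquad e^{-u^2/2}\mathbf 1\{u\le1\}\ge1-(u^2\wedge1).
\]
Since $\chi_a\ge0.99$ within distance one of $\theta_i$, we obtain
\[
\int|x-\theta_i|^2\tilde f^2d\mu_a\le r^2,\qquad\int\tilde f^2d\mu_a\ge0.99(1-r^2)\ge0.74.
\]
Lemma~\ref{lem:band}(ii) gives $g$ with $\|g-\tilde f\|_\infty\le M^{-3}$ and $\|g\|_{1/5000}\le M^p$. The bandwidth ratio is absolute, so this requirement on $p$ does not involve $C_0$. By Lemma~\ref{lem:window}, $\int|x-\theta_i|^2(g-\tilde f)^2d\mu_a\le M^{-4}$. Together with \eqref{eq:rlow}, this yields $\int g^2d\mu_a\ge1/2$ and $\int|x-\theta_i|^2g^2d\mu_a\le2r^2$. These bounds imply \eqref{eq:g}.

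\emph{Step 4. The test is passed.} Approximate $g$ by $f_h$ as in Proposition~\ref{prop:mom}(ii). Since $|x-\theta_i|^2\le2(R^2+|x-a|^2)$ and $R/\rho\le M$, we get
\[
\mathsf m(h)\ge\frac14,\qquad\int|x-\theta_i|^2f_h^2\,d\mu_a\le\Big(\frac\rho{900}\Big)^2\mathsf m(h).
\]
On the atoms, $|Px-b|\le2|x-\theta_i|+\rho/200$. Also $M^{-3p}|h|^2\le M^{2-p}$. Hence $\mathsf q(h)\le\mathsf m(h)/10^4$. By Step 1, the test is passed. By Step 2, the resulting report is within $\rho/4$ of $\theta_i$, whichever vector the algorithm selects. \qed

\subsection{Proof of Proposition~\ref{prop:weights}}

Write $\omega=\omega_\mu(1/M_*)\le\sigma^7$, and recall that $k\le1/w\le1/\varepsilon$. We work on the events of Propositions~\ref{prop:mom} and~\ref{prop:loc}.

\emph{Step 1. All atoms are eligible.} Fix $i$ and let $\delta=\sigma^3/8000$. One of the $k$ annuli $\{l\delta/k<|x-\theta_i|<(l+1)\delta/k\}$, $0\le l<k$, contains no atom. So there is a set $I$ of atoms, containing $\theta_i$ and lying within $\delta$ of it, such that $(\delta/k)\mathbf 1_I$ is the restriction of a $1$-Lipschitz function with values in $[0,1]$. Lemma~\ref{lem:dual} gives $f$ with
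\[
\|f-\mathbf 1_I\|_\infty\le k\omega/\delta\le1/2,\qquad\|f\|_{1/4}^2\le16k^3M_*/\delta^2.
\]
Since $\int f^2d\mu\ge w/4$,
\[
r_i(1/M)^2\le\delta^2+\frac4{w\delta^2}\Big(k^2\omega^2+\frac{16k^3M_*}M\Big)\le\delta^2+\frac{68\sigma^{14}}{\varepsilon^4\delta^2}\le4\delta^2
\]
for small $c_0$. Every atom is thus eligible at $\rho\ge\sigma^3/2$. The list $\cC$ has at most $k$ points and is within Hausdorff distance $\sigma^3$ of $\operatorname{supp}\mu$.

\emph{Step 2. The kernel integrals.} Fix $y\in\cC$ and write $\kappa=\kappa_y$. The nearest anchor $a$ is within $3R/2$ of $y$. Splitting the integral at $|x-y|=R/2$ and using Lemma~\ref{lem:window},
\[
0\le\int\kappa\,d(\mu-\mu_a)\le Me^{-J}+4\sigma^2/R^2\le\sigma^2.
\]
Completing the square gives
\[
\Lambda_y(h)=\int\kappa\,d\mu_a-\int\frac{(f_h-\kappa)^2}\kappa\,d\mu_a-M^{-3p}|h|^2.
\]
The plug-in error is at most $M^{-8p}(1+|h|^2)$. Hence $\hat\Lambda_y$ is strictly concave, and $\hat u(y)\le\int\kappa\,d\mu_a+M^{-8p}$.

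For the reverse bound, apply Lemma~\ref{lem:dual} to the $1$-Lipschitz function $\sigma\kappa$. This gives $f$ with $\|f-\kappa\|_\infty\le\omega/\sigma$ and $\|f\|_{1/4}\le M$. Put $\tilde f=fe^{-u^2/4}$, where $u=|x-y|$. Then $\|\tilde f\|_{1/2}\le M$, and on the atoms
\[
\frac{(\tilde f-\kappa)^2}\kappa\le\frac{2\omega^2}{\sigma^2}e^{-u^2/2}\Big(1+\frac{u^2}{\sigma^2}\Big)+2\kappa\,(1-e^{-u^2/4})^2\le5\sigma^2.
\]
Now apply Lemma~\ref{lem:band}(ii) with $\gamma=M^{-3}$, followed by Proposition~\ref{prop:mom}(ii). Since $1/\kappa\le M^2(1+|x-a|^2/R^2)$, Lemma~\ref{lem:window} shows that the resulting $h$ satisfies $|h|\le M^{p+1}$ and $\int(f_h-\tilde f)^2\kappa^{-1}d\mu_a\le\sigma^2$. Evaluating $\hat\Lambda_y$ at this $h$, we conclude that
\[
\Big|\hat u(y)-\int\kappa_y\,d\mu\Big|=O(\sigma^2).
\]

\emph{Step 3. The fitted measure.} The kernel is $(1/\sigma)$-Lipschitz in each variable. Moving every atom of $\mu$ to its nearest point of $\cC$ therefore gives a feasible measure with objective value $O(\sigma^2)$. Let $\xi=\hat\mu-\mu$. It follows that $|\int\kappa_y\,d\xi|=O(\sigma^2)$ for $y\in\cC$. By the Lipschitz property, the same holds for $y\in\operatorname{supp}\mu$. Hence
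\[
\iint\kappa_y(x)\,d\xi(x)\,d\xi(y)=O(\sigma^2).
\]

\emph{Step 4. From the kernel to transport.} Join two points of $\operatorname{supp}\xi$ when they are within $\sqrt\sigma$ of each other. There are at most $2k$ points, so each connected component $S$ has diameter at most $2k\sqrt\sigma$. Pairs in different components contribute at most $4\sigma$ in absolute value to the double integral. Since $\kappa_y(x)=\int_0^\infty e^{-v}e^{-v|x-y|^2/\sigma^2}dv$, Lemma~\ref{lem:trace}, applied to the points of $S$, shows that pairs within $S$ contribute at least $\xi(S)^2/(2k)$. Therefore $\sum_S\xi(S)^2=O(k\sigma)$, and
\[
\W(\hat\mu,\mu)\le4k\sqrt\sigma+\sum_S|\xi(S)|=O(k\sqrt\sigma).
\]
This is at most $\varepsilon$ for small $c_0$. \qed

\section{Proofs for Section~\ref{sec:lower}}

\subsection{Proof of Lemma~\ref{lem:tv}}

The functions $u_j=K(\cdot-\theta_j)^{1/2}$ satisfy $\ip{u_i}{u_j}^2=G_{ij}$ in $L^2$. Diagonalize $\sum_jc_j\,u_j\otimes u_j=\sum_{l\le k}s_l\,v_l\otimes v_l$, with $v_l$ orthonormal in the span of the $u_j$. Then $\sum_jc_ju_j^2=\sum_ls_lv_l^2$ pointwise. The $L^1$ norm of this function is at most $\sum_l|s_l|\le(k\sum_ls_l^2)^{1/2}=\sqrt k\,|c|_G$. \qed

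\subsection{Proof of Proposition~\ref{prop:lower}}

We identify vectors in $\R^k$ with signed measures on the atoms, and we use Lemma~\ref{lem:tv} and $kw\le1$ throughout.

(i) Let $c$ attain $\omega_\mu(\tau)$, and put $\nu=\mu+wc$. Since $c$ sums to zero, $\|c\|_\infty\le1/2$, so $\nu\in\cN(\mu)$. The total variation distance is at most $w\sqrt{k\tau}/2\le\sqrt\tau/2$.

(ii) Write $r=r_i(\tau)$ and $m=\mu(B)\ge w$. Let $f$ minimize $\int(\mathbf 1_B-f)^2d\mu+\tau\|f\|_{1/4}^2$, and call the minimum $b^2$. Inserting $f$ into \eqref{eq:ri} and using the triangle inequality gives
\[
r(\sqrt m-b)\le r\sqrt m/2+b,\qquad\text{so}\qquad b\ge\sqrt w\,(r\wedge1)/4.
\]
Define $c_j=w_j(\mathbf 1_B-f)(\theta_j)/b$. The first-order condition for $f$ reads $bc=\tau G^{-1}f$. It follows that
\[
\|c\|_1\le1,\qquad|c|_G\le\sqrt\tau,\qquad c(B)=b.
\]
By Lemma~\ref{lem:trace}, $|\sum_jc_j|\le\sqrt{k\tau}$. Subtract this sum at one atom outside $B$. The resulting vector $c'$ sums to zero and satisfies $c'(B)=b$, $\|c'\|_1\le2$ and $|c'|_G\le2\sqrt{k\tau}$. The measure $\nu=\mu+wc'/4$ has the required properties.

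(iii) We may assume $k\lambda\le1/4$, since otherwise the bound exceeds one. Let $c$ be a unit eigenvector for $\lambda$, and put $c'=c-(\sum_jc_j)\mu$. Lemma~\ref{lem:trace} gives $|\sum_jc_j|\le\sqrt{k\lambda}$. So $c'$ sums to zero, $|c'|\ge1/2$ and $|c'|_G\le2\sqrt{k\lambda}$. Take the largest $s$ for which $\nu=\mu+sc'$ is nonnegative. Then one weight of $\nu$ vanishes. Since $\|sc'\|_1\le2$, we have $s\le4$, and the total variation distance is at most $4k\sqrt\lambda$. \qed

\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Anderson, J., Belkin, M., Goyal, N., Rademacher, L. and Voss, J. (2014). The more, the merrier: the blessing of dimensionality for learning large Gaussian mixtures. \emph{COLT}.

Backus, G. and Gilbert, F. (1968). The resolving power of gross Earth data. \emph{Geophys. J. R. Astron. Soc.} 16.

Barthelm\'e, S. and Usevich, K. (2021). Spectral properties of kernel matrices in the flat limit. \emph{SIAM J. Matrix Anal. Appl.} 42.

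Bhaskara, A., Charikar, M., Moitra, A. and Vijayaraghavan, A. (2014). Smoothed analysis of tensor decompositions. \emph{STOC}.

Diakonikolas, I. and Kane, D. M. (2024). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

Doss, N., Wu, Y., Yang, P. and Zhou, H. H. (2023). Optimal estimation of high-dimensional Gaussian location mixtures. \emph{Ann. Statist.} 51.

Gassiat, \'E. and Naulet, Z. (2026). Minimax estimation of the order of separated Gaussian location mixtures. arXiv:2612.04129.

Heinrich, P. and Kahn, J. (2018). Strong identifiability and optimal minimax rates for finite mixture estimation. \emph{Ann. Statist.} 46.

Hsu, D. and Kakade, S. M. (2013). Learning mixtures of spherical Gaussians: moment methods and spectral decompositions. \emph{ITCS}.

Hundrieser, S., Manole, T., Litskevich, D. and Munk, A. (2025). Local Poisson deconvolution for discrete signals. arXiv:2508.00824.

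L\'arusson, F. and Sigurdsson, R. (1998). Plurisubharmonic functions and analytic discs on manifolds. \emph{J. Reine Angew. Math.} 501.

Lasserre, J. B. (2011). A new look at nonnegativity on closed sets and polynomial optimization. \emph{SIAM J. Optim.} 21.

Leiner, J., Duan, B., Wasserman, L. and Ramdas, A. (2025). Data fission: splitting a single data point. \emph{J. Amer. Statist. Assoc.} 120.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. \emph{STOC}. arXiv:2112.00706.

Moitra, A. and Valiant, G. (2010). Settling the polynomial learnability of mixtures of Gaussians. \emph{FOCS}.

Nguyen, H., Le, D., Rinaldo, A. and Ho, N. (2026). On the geometry of separation in finite Gaussian mixtures. arXiv:2606.16179.

Ohsawa, T. and Takegoshi, K. (1987). On the extension of $L^2$ holomorphic functions. \emph{Math. Z.} 195.

Regev, O. and Vijayaraghavan, A. (2017). On learning mixtures of well-separated Gaussians. \emph{FOCS}.

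Tuan, D. N. and Hiep, D. Q. (2026). Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

Vyb\'iral, J. (2020). A variant of Schur's product theorem and its applications. \emph{Adv. Math.} 368. arXiv:1909.11726.

Wu, Y. and Yang, P. (2020). Optimal estimation of Gaussian mixtures via denoised method of moments. \emph{Ann. Statist.} 48.

\endgroup
\end{document}
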